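\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\HH}{\mathbb H}
\newcommand{\UU}{\mathcal U}\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}\newcommand{\BB}{\mathcal B}
\newcommand{\eps}{\epsilon}\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\inter}{\operatorname{int}}
\newcommand{\core}{\operatorname{core}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The full horseshoe for real degree]{The full renormalization horseshoe\\ for unimodal maps of large real degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

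\begin{abstract}
For every sufficiently large real $\ell$, we construct the full renormalization horseshoe of unimodal maps $\phi(|x|^\ell)$. It is uniformly hyperbolic, and it attracts all infinitely renormalizable maps at one exponential rate, with no restriction on the combinatorics. The argument rests on a Schwarz Lemma for quadratic differentials with slowly varying majorants. For non-integer $\ell$ it needs neither complex bounds nor a quasisymmetric conjugacy given in advance.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Universality and the critical exponent}
The universality discovered by Feigenbaum \cite{F} and by Coullet and Tresser \cite{TC} is observed in the family $|x|^\ell+c$ for every real $\ell>1$. Its explanation by Sullivan, McMullen and Lyubich \cite{S,McM,L1} requires $\ell$ to be an even integer, so that the maps are holomorphic at the critical point. Under this assumption the theory was extended from bounded to arbitrary combinatorics by Lyubich \cite{L2} for $\ell=2$. Avila and Lyubich \cite{AL} then constructed the full horseshoe, and proved exponential convergence to it, in every even degree. They mention fractional degrees as a further problem.

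We prove exponential convergence to the full horseshoe, together with its hyperbolicity, for all large real degrees.

\subsection{Statement of the result}
Put $Q(x)=|x|^\ell$. Let $\UU_\ell$ consist of the maps $f=\phi\circ Q:[-1,1]\to[-1,1]$ such that $\phi$ is real analytic on $[0,1]$, $\phi'<0$, $\phi(1)=-1$, $f'(-1)>1$, and the Schwarzian derivative $Sf$ is negative away from $0$. Up to rescaling, this class contains the infinitely renormalizable maps $|x|^\ell+c$. A family in $\UU_\ell$ is \emph{bounded} if the $\phi$ extend holomorphically to a common neighborhood of $[0,1]$ on which $\log|\phi'|$ is uniformly bounded.

A map $f$ is \emph{renormalizable} with period $p\ge2$ if there is an $r$ such that $f^p(rx)/r\in\UU_\ell$ and the intervals $f^k([-|r|,|r|])$, $0\le k<p$, have disjoint interiors. For the least such $p$, the rescaled map is the \emph{renormalization} $Rf$, and the order of these intervals is its \emph{combinatorics}. Let $\Theta$ be the countable set of all combinatorics.

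\begin{main}
There is an $\ell_0$ with the following property. For every real $\ell\ge\ell_0$ there exist $\lambda<1$ and a continuous map $\pi:\Theta^\Z\to\UU_\ell$ with precompact image such that:
\begin{enumerate}
\item $\pi(\theta)$ is renormalizable with combinatorics $\theta_0$, and $\pi$ semi-conjugates the shift to $R$. Each $\theta$ is the combinatorics of exactly one bounded two-sided orbit of $R$.
\item If $f\in\UU_\ell$ is infinitely renormalizable with combinatorics $(\theta_n)_{n\ge0}$, then
$$\sup_{[-1,1]}|R^nf-R^n\pi(\theta)|\le C\lambda^n.$$
The constant $C$ is independent of $\theta$ and uniform over bounded families.
\item $R$ is uniformly hyperbolic along these orbits, with one unstable direction.
\end{enumerate}
\end{main}

Theorems \ref{conv} and \ref{hyp} are more precise. In particular, the geometry of the renormalization cycles is universal as well, however long the cycles are.

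We do not compute $\ell_0$, and we do not treat smaller exponents. The size of $\ell$ matters only in Lemma \ref{fold}. Nor do we claim that $\pi$ is injective: it is the two-sided orbits that we identify with the full shift.

\subsection{Outline of the proof}\

\emph{Tame differentials} (\S\ref{tame}). For even $\ell$, pushing a quadratic differential forward by $Q$ does not increase its $L^1$-norm. For other $\ell$ a fraction of a sheet is left over. We measure a differential by the mass of a majorant that varies slowly in the hyperbolic metric. For large $\ell$, cancellation among the sheets pays for the fractional one. The mass then drops at every scale where the differential is not close to a multiple of $dz^2/z^2$.

\emph{Dichotomy} (\S\ref{lin}). A return map moves the pole of $dz^2/z^2$ to its critical value. So mass is lost on every renormalization level, whatever the period. By duality, the linearized renormalization equation has a uniformly bounded inverse. We prove this along all pseudo-orbits with small jumps.

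\emph{Horseshoe} (\S\ref{horse}). The jumps can therefore be removed by a homotopy, which gives a closing lemma. Periodic points are non-degenerate, so their uniqueness propagates from even $\ell$ to all $\ell\ge\ell_0$. Finally, two orbits with the same combinatorics are shadowed by the same periodic orbit.

\subsection{Comparison with earlier approaches}
For every $\ell>1$, Epstein \cite{E} constructed a period doubling fixed point, and Martens \cite{Ma} constructed periodic points of all types. Cruz and Smania \cite{CS} studied period doubling for $\ell$ near an even integer. The closest result to ours is due to Gorbovickis and Yampolsky \cite{GY}. Given a \emph{finite} set of combinatorics, they obtain a globally attracting hyperbolic horseshoe for $\ell$ in a neighborhood of the even integers, which depends on the set. When the periods are unbounded, there is no bounded geometry and no bound on $DR$, so structural stability does not apply.

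Pushing forward quadratic differentials is Thurston's method \cite{DH}, applied to real maps by Tsujii \cite{T}. The role of $dz^2/z^2$ as the obstruction to contraction is familiar from \cite{HSS}. Levin, Shen and van Strien \cite{LSS} used large real exponents to prove transversality under a combinatorial restriction. The estimates of \S\ref{real} are classical \cite{GJ,S,MvS}. The passage from bounded response to exponential dichotomy goes back to Perron, and the closing argument follows Anosov's.

\subsection{Basic notation}
$\HH$ is the upper half-plane and $\D_r=\{|z|<r\}$. For a unimodal map $f$, we put $c_1=f(0)$, $c_2=f^2(0)$ and $\core f=[c_2,c_1]$. The pullback of a vector field is $h^*v=v\circ h/h'$. For a map or a field $h$, its rescaling is $h_{[r]}(x)=rh(x/r)$. Unless stated otherwise, constants $C$ depend only on $\ell$. We always assume $\ell\ge24$.

\section{Returns, real bounds, and links}\label{real}

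We use the Minimum Principle, Singer's Theorem and the real Koebe Principle as in \cite{MvS}. All constants in this section are locally uniform in $\ell$.

\subsection{Returns}
We need to renormalize slightly beyond the end of a renormalization window. A \emph{return} of $f\in\UU_\ell$ is a pair $(p,r)$, $p\ge3$, with the following properties, where $J=[-|r|,|r|]$, $b=-r$ and $g(x)=f^p(rx)/r$:
\begin{itemize}
\item[R1.] $b$ is a fixed point of $f^p$ with multiplier greater than $1$;
\item[R2.] $f^k(J)\cap\inter J=\emptyset$ for $0<k<p$;
\item[R3.] $g(0)\ge0$, and $f^{p-1}$ takes at least half of $f(J)$ into $J$.
\end{itemize}
We write $g=\RR f=\phi_g\circ Q$. Note that $g(0)>1$ is allowed. The intervals
$$K_k=f^k(J)\cap f^{-(p-k)}(J),\qquad 1\le k\le p,$$
have disjoint interiors, and $f(K_k)\supset K_{k+1}$ cyclically. Put $d_k=|K_k|$ and, for $k<p$, $s_k=d_k/\dist(0,K_k)$.

\begin{lem}\label{sums}
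We have $|Df^{p-k}|\ge1$ on $K_k$. Consequently
$$d_k\le2|r|,\qquad s_k\le 2,\qquad \sum d_k^2\le4|r|,\qquad\sum s_k^{3/2}\le C.$$
\end{lem}

\begin{proof}
A cycle that avoids $\inter J$ is repelling. Otherwise its immediate basin would contain $0$, and hence $b$ or $-b$.

Consider a component of the set
$$\{x:\ |x|>|r|,\quad |f^n(x)|<|x|<|f^i(x)|\ \text{ for }0<i<n\}.$$
If $x$ is an endpoint, then $x$ or $-x$ is periodic, and its orbit comes no closer to $0$ than $|x|$. Thus $|f^n(x)|=|x|$ and $|Df^n(x)|\ge1$. By the Minimum Principle, $|Df^n|\ge1$ on the component. Cut the orbit of a point of $\inter K_k$, up to its entry to $\inter J$, at the successive minima of $|x|$. Each segment is of the above kind, which proves the first claim. For the last one, note that $s_k^{3/2}\le C|r|^{1/2}\int_{K_k}|x|^{-3/2}dx$.
\end{proof}

\begin{lem}\label{koebe}
There is an $a\in(1,2)$ such that if $f$ lies in a bounded family and $|r|$ is small enough (in terms of the family), then $f^{p-1}$ maps an interval containing $K_1$ diffeomorphically onto $a^2J$.
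\end{lem}

\begin{proof}
For $3\le j\le p$, let $T\supset f(J)$ be the maximal interval of monotonicity of $f^{j-1}$. On each side of $K_j$, the interval $f^{j-1}(T)$ contains some $K_l$ with $l<j$. Indeed, either an earlier image of that side covers half of $J$, or the side reaches $-1$ and covers the leftmost interval $K_2$. Taking $j=p$, we see that it is enough to exclude $K_i\subset a^2J$ for $i<p$.

If this inclusion holds, then $K_{i+1}$ lies within $C(a-1)|K_1|$ of the endpoint $f(b)$ of $K_1$. Let $K_j$ be the shortest of our intervals. The map $f^{j-1}$ has bounded distortion on a definite scaled neighborhood of $K_1$. This follows from $s_1\le2$ if $j\le2$, and from the Koebe Principle if $j\ge3$. So for $a$ close to $1$, the interval $f^{j-1}(K_{i+1})$ is shorter than $K_j$. But it contains one of the $K_l$, a contradiction.
\end{proof}

\subsection{The limit class}
Let $\KK=\KK_\ell$ be the set of maps $\phi\circ Q$, with $\phi$ decreasing and $\phi(1)=-1$, such that:
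\begin{itemize}
\item $\psi=\phi^{-1}$ extends univalently to $\C_a=(\C\setminus\R)\cup(-a,a)$;
\item $c_2\le0\le c_1\le1$, and no cycle of period $1$ or $2$ has multiplier in $(-1,1)$;
\item $\psi(-x)\le x^\ell$ for $1\le x<a$.
\end{itemize}
This set is compact. Its elements have negative Schwarzian and satisfy $c_2<0<c_1$. They also satisfy $f'(-1)>1$. Indeed, if $f'(-1)=1$, the last condition gives $f''(-1)\le0$. Then $Sf<0$ gives $f'<1$ on $(-1,0)$, so that $c_1<0$.

\begin{prop}\label{bounds}
There is a convex complex neighborhood $\Omega'$ of $[0,1]$ such that the following holds for $f$ in any bounded family.
\begin{enumerate}
\item Consider a return with $g(0)\le a$ and $|r|$ small enough. The maps
$$\Gamma_k(Y)=f^{k-1}(\phi(|r|^\ell Y)),\qquad1\le k\le p,$$
extend univalently to $\Omega'$, with $C^{-1}d_k\le|\Gamma_k'|\le Cd_k$. For $k<p$ we also have $|\Re\Gamma_k|\ge\dist(0,K_k)/2$.
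\item If $f$ is infinitely renormalizable, then the scaling factor of $R^n$ tends to $0$ and $R^nf$ approaches $\KK$, uniformly over the family.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Lemma \ref{koebe} and the Koebe Principle bound $\Gamma_k''/\Gamma_k'$ on $[0,1]$. If the claim holds for the indices below $k$, the chain rule gives $|S\Gamma_k|\le C\sum s_i^2+o(1)\le C$ on $\Omega'$. The nonlinearity $u=\Gamma_k''/\Gamma'_k$ solves $u'=S\Gamma_k+u^2/2$. So it stays bounded on $\Omega'$ if $\Omega'$ is thin enough, and the induction continues.

(2) This is Sullivan's theorem \cite{S}, \cite[Ch.~VI, \S2]{MvS}. We recall why the periods play no role. Without smallness of $r$, the proof of Lemma \ref{koebe} gives constants depending on the family. So the $R^nf$ have bounded derivatives, and each renormalization shrinks $J$ by a definite factor.

The inverse branch of $f^{p-1}\circ\phi$ over $aJ$ is a composition of roots and of restrictions of $\phi^{-1}$ to intervals of length $O(d_k)$. In the Poincar\'e metrics of the intervals, the roots are weak contractions, and each restriction is $O(d_k^2)$-close to a M\"obius map. Substituting these M\"obius maps changes the composition by $O(|r|)$ and makes it univalent on the slit plane. The other conditions defining $\KK$ pass to the limit, since all cycles of $f$ are repelling.
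\end{proof}

Fix a convex symmetric neighborhood $\Omega\Subset\Omega'$ of $[0,1]$, so thin that the $\phi$ from $\KK$ are univalent near $\overline\Omega$. We identify $f$ with $\phi$, and let $\|\cdot\|$ be the sup norm on $\Omega$. Tangent vectors form the Banach space $\BB$ of real-symmetric functions $X$, holomorphic on $\Omega$ and continuous on $\overline\Omega$, with $X(1)=0$.

By compactness there is an $\eta>0$ such that all $f\in\UU_\ell$ near $\KK$ have $c_2<-4\eta$ and $c_1>4\eta$, and those renormalizable with period $2$ have $c_1<1-4\eta$. For $f$ near $\KK$ we also have $f(\core f)=\core f\subset[-c_1,c_1]$.

\subsection{Links}
An \emph{$(\eps,\rho)$-link} $f\to f_+$ consists of maps $f,f_+\in\UU_\ell$ within $\eps$ of $\KK$, and a return of $f$ with $|r|<\rho$, such that $\|f_+-\RR f\|<\eps$ and
\begin{equation}\label{alt}
\text{either $b$ has exact period $p$,}\quad\text{or }f_+(0)<1-2\eta.
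\end{equation}
The difference $f_+-\RR f$ is the \emph{jump}. A \emph{chain} is a sequence of consecutive links. Both $\eps$ and $\rho$ will be small.

\begin{lem}\label{gap}
There is an $\eta'>0$ such that, for any link, the $\eta'$-neighborhood $U$ of $\core f_+$ satisfies $rU\cap f^k(J)=\emptyset$ for $0<k<p$. The return persists under small perturbations of $f$ and $\ell$. The resulting operator $\RR$ is smooth, and $D\RR:\BB\to\BB$ is compact.
\end{lem}

\begin{proof}
Suppose that $f^k(J)$ comes within $2\eta'|r|$ of $J$. Let $J_k\supset K_k$ be the pullback of $J$ under $f^{p-k}$. It misses $\inter J$, because the orbit of $b$ does. Its inner endpoint $x$ is within $C(\eta'+\eps)|r|$ of $\pm b$. Hence $f^p(x)=f^k(b)$ is a fixed point of $f^p$ within $C(\eta'+\eps)|r|$ of $b$. Since $\RR f$ expands a definite neighborhood of $-1$, this forces $f^k(b)=b$.

This proves the first claim when $b$ has exact period $p$. In the other case of \eqref{alt} we have $U\subset(-1,1)$, and R2 applies.

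We have also shown that $f^k(J)$ can touch $J$ only when $f^k(b)=b$, which is a persistent relation. So R2 is an open condition, and so are R1 and R3. The remaining claims follow from Proposition \ref{bounds}(1), as $\Omega\Subset\Omega'$.
\end{proof}

\section{Tame differentials and the Schwarz Lemma}\label{tame}

\subsection{Pairs}
Write $z=x+iy$. A \emph{pair} $(q,\sigma)$ consists of a holomorphic quadratic differential $q\,dz^2$ on $\HH$ and a positive, integrable, locally Lipschitz area density $\sigma\ge|q|$. It is \emph{$(\kappa,r)$-tame} if
$$y\,|\nabla\log(y^2\sigma)|\le6+\frac{\kappa y^2}{|z|^2+r^2}.$$
We say \emph{tame} when $\kappa=0$, and \emph{almost tame} when $(\kappa,r)=(1,0)$. Each of these conditions is preserved under sums. Pairs are extended to $-\HH$ by reflection.

A \emph{field} is a compactly supported Lipschitz function $v:\R\to\R$. We put
$$\langle q,v\rangle=\Re\int_\HH q\,\db V,$$
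where $V$ is a compactly supported, real-symmetric Lipschitz extension of $v$. By Stokes' formula, the choice of $V$ does not matter.

The \emph{mass at scale $r$} is $m_r=m_r(\sigma)=r^2\sigma(i|r|)$. An almost tame pair satisfies $\sigma\le Cm_1y^{-9}$ on $\HH\cap\D_4$. A smooth field $\tau$ supported in $[-2,2]$ has the almost holomorphic extension
\begin{equation}\label{ext}
V=\chi(y)\sum_{j=0}^{10}\tau^{(j)}(x)\frac{(iy)^j}{j!},\qquad \db V=O(y^{10}),
\end{equation}
where $\chi$ is an even cutoff function supported in $(-1,1)$ and equal to $1$ near $0$. Hence
\begin{equation}\label{smooth}
|\langle q,\tau_{[r]}\rangle|\le Cm_r\|\tau\|_{C^{12}}.
\end{equation}

\begin{lem}\label{pick}
Let $\varphi:\HH\to\pm\HH$ be univalent. The pullback $(q\circ\varphi\cdot\varphi'^2,\ \sigma\circ\varphi\cdot|\varphi'|^2)$ of a tame pair is tame. If $\varphi(\HH)$ lies in a quadrant, the pullback of an almost tame pair is tame too.
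\end{lem}

\begin{proof}
Let $\nu\le1$ be the norm of $D\varphi$ in the hyperbolic metric. A univalent map $a_1z+a_2z^2+\cdots$ of the unit disk into itself satisfies Pick's inequality $|a_2|\le2|a_1|(1-|a_1|)$ \cite{P}. In invariant form, it says that $y|\nabla\log\nu|\le2(1-\nu)$.

Pullback replaces $y^2\sigma$ by $\nu^2\,(y^2\sigma)\circ\varphi$. So a bound $G$ on the hyperbolic gradient of its logarithm becomes $\nu G+4(1-\nu)$, which is at most $6$ if $G=6$. In the second case put $\alpha=\arg\varphi(z)$. Then $G=6+\sin^2\alpha$, while $\nu\le|\cos\alpha|$ by the usual Schwarz Lemma. Thus $\sin^2\alpha\le2(1-\nu)$, and the new bound is again at most $6$.
\end{proof}

\subsection{Passing through the critical point}
Let $s_0=2\pi\lfloor\ell/6\rfloor$ and $s_1=\pi\ell-s_0$. We use the coordinate $\zeta=t+is=\ell\log z$, in which $\HH$ is the strip $0<s<\pi\ell$. Write the pair as $(\Phi,\hat\sigma)$ in this coordinate, and put
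$$\mu(t)=\int_{s_0}^{s_1}\hat\sigma\,ds,\qquad M(t)=\Re\int_{s_0}^{s_1}\Phi\,ds.$$
The \emph{defect} of the pair is $\Delta=\int_\R(\mu-|M|)\,dt$. The part of this integral that comes from $|r|<|z|<2|r|$ is denoted by $\Delta_r$.

\begin{lem}[Schwarz Lemma for $Q$]\label{fold}
There is an $\ell_0$ such that the following holds for $\ell\ge\ell_0$. For every almost tame pair $(q,\sigma)$ there is a tame pair $(\tilde q,\tilde\sigma)$ with
$$\int\tilde\sigma\le\int\sigma-\frac\Delta8,\qquad
\langle\tilde q,w\rangle=\langle q,Q^*w\rangle\quad\text{for all fields $w$ with }w(0)=0.$$
\end{lem}

\begin{proof}
In this proof all constants are absolute. For $s_0-2\pi\le s\le s_1+2\pi$ we have $|\nabla\log\hat\sigma|\le C/\ell$. So $\hat\sigma$ is comparable to $\mu(t)/\ell$ there, and $|\mu'|\le C\mu/\ell$.

\emph{Replacing the middle sector.} Extend $M$ holomorphically to $|\Im\zeta|<2\pi$ by
$$M(\zeta)=\frac12\int_{s_0}^{s_1}\Big(\Phi(\zeta+is)+\overline{\Phi(\bar\zeta+is)}\Big)ds.$$
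Differentiation leaves only boundary terms. Hence $|M'|\le C\mu/\ell$, and on the real line $M'(t)=\Im\Phi(t+is_1)-\Im\Phi(t+is_0)$. Define
$$\Psi(\zeta)=\frac1{4\pi}\int_\R\frac{M(\zeta-i\pi-u)}{\cosh^2(u/2)}\,du .$$
This function is real on the line $s=\pi$. The Fourier transform of $\frac14\cosh^{-2}(u/2)$ is $\pi\omega/\sinh\pi\omega$, so $\frac12\int_0^{2\pi}\Psi(t+is)\,ds=M(t)$. By symmetry and by differentiation,
\begin{equation}\label{psi}
\int_0^\pi\Re\Psi(t+is)\,ds=M(t),\qquad \Im\Psi(t)=-M'(t).
\end{equation}
On the strip $Z=\{0<s<\pi\}$ we have $|\Psi'|\le C\mu/\ell$, and therefore $|\Psi-M(t)/\pi|\le C\mu/\ell$. Put $\sigma_*=\max(|\Psi|,\mu/2\pi)$ on $Z$. Then $|\nabla\log\sigma_*|\le C/\ell$. So $(\Psi,\sigma_*)$ is a tame pair when $Z$ is identified with $\HH$ by $\exp$.

\emph{The mass of $\sigma_*$.} If $|M(t)|\le\frac23\mu(t)$, then for large $\ell$
$$\int_0^\pi\sigma_*\,ds\le\tfrac34\mu\le\mu-\tfrac14(\mu-|M|).$$
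Otherwise $\Re\Psi$ has the sign of $M$ on this vertical segment, and $|\Re\Psi|\ge\mu/2\pi$. Thus $\sigma_*=|\Psi|\le|\Re\Psi|+\pi(\Im\Psi)^2/\mu$. Using \eqref{psi} in this second case, we get
\begin{equation}\label{mass}
\int_Z\sigma_*\le\int\mu\,dt-\frac\Delta4+\pi\int_Z\frac{(\Im\Psi)^2}\mu.
\end{equation}
To estimate the last term, consider the harmonic function
$$\beta(t,s)=\Im\Phi(t+is_0+is)-\Im\Phi(t+is_1-is).$$
By \eqref{psi}, $\Im\Psi-\beta$ vanishes for $s=0$ and equals $-\beta$ for $s=\pi$. The mean value property bounds $\beta(t,\pi)^2$ by the integral of $C(\Im\Phi)^2$ over two unit disks in $\{s_0<s<s_1\}$. The Poisson kernel of $Z$ decays like $e^{-|t|}$, while $|\mu'|\le\mu/2$. Hence
$$\int_Z\frac{(\Im\Psi)^2}\mu\le C\int_{s_0<s<s_1}\frac{(\Im\Phi)^2}\mu
\le\frac C\ell\int_{s_0<s<s_1}\frac{(\Im\Phi)^2}{\hat\sigma}\le\frac C\ell\,\Delta.$$
In the last step we used $(\Im\Phi)^2\le2\hat\sigma(\hat\sigma\mp\Re\Phi)$, with the sign chosen so that $\pm M(t)\ge 0$. For large $\ell$, \eqref{mass} now gives $\int_Z\sigma_*\le\int\mu\,dt-\Delta/8$.

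\emph{The other sheets.} Cut $\{s<s_0\}$ and $\{s>s_1\}$ into strips of height $\pi$. Each of them lies in a quadrant, and is mapped conformally onto $\pm\HH$ by $z^\ell$ or $(-z)^\ell$. Transport $(q,\sigma)$ by these maps. By Lemma \ref{pick} we obtain tame pairs, of total mass $\int\sigma-\int\mu\,dt$. Let $(\tilde q,\tilde\sigma)$ be their sum with $(\Psi,\sigma_*)$. It has the required mass.

\emph{Duality.} Let $W$ extend $w$, and put $U(\zeta)=e^{-\zeta}W(e^\zeta)$. This function is bounded, Lipschitz, $2\pi i$-periodic, and real for $s\in\pi\Z$. Let $\hat U$ equal $U(\zeta)$ for $s\le s_0$, $U(t)$ for $s_0\le s\le s_1$, and $U(\zeta-i\pi\ell)$ for $s\ge s_1$. Then $z\hat U/\ell$ is a Lipschitz extension of $Q^*w$.

The strips of height $\pi$ contribute equally to the two pairings. The middle sector contributes $\frac12\int M(t)U'(t)\,dt$ to $\langle q,Q^*w\rangle$. The function $U(\zeta)-U(t)$ vanishes for $s=0$, and both it and $\Psi$ are real for $s=\pi$. So Stokes' formula and \eqref{psi} give
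$$\Re\int_Z\Psi\,\db U=\frac12\Re\int_Z\Psi\,U'(t)=\frac12\int M(t)U'(t)\,dt.\qedhere$$
\end{proof}

From now on $\ell\ge\ell_0$. A small defect forces $q$ to be close to a multiple of $dz^2/z^2$, which we use in the following form.

\begin{lem}\label{flat}
For every $B$ there is a $C$ with the following property. Let $(q,\sigma)$ be almost tame, and let $\tau$ be supported in $[-2,2]$, with $\|\tau\|_{C^{12}}\le B$ and $\tau(0)=0$. Then
\begin{align*}
m_r&\le|\langle q,\tau_{[r]}\rangle|+C\Delta_r&&\text{if }\tau'(0)=1,\\
|\langle q,\tau_{[r]}\rangle|&\le\tfrac12m_r+C\Delta_r&&\text{if }\tau'(0)=0.
\end{align*}
\end{lem}

\begin{proof}
Normalize so that $r=1$ and $m_1=1$. By \eqref{smooth}, only small values of $\Delta_1$ matter. Normalized pairs form a normal family. If $\Delta_1\to0$, then in any limit $z^2q$ is real and $|q|=\sigma$ on an annular sector whose closure contains $i$. Hence $q=\pm z^{-2}$. By \eqref{ext} and dominated convergence, $\langle q,\tau\rangle\to\mp\frac\pi2\tau'(0)$, uniformly in $\tau$.
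\end{proof}

\subsection{Passing through a small jump}
Let $h$ be a smooth diffeomorphism of $\R$, equal to the identity outside $[-2,2]$, with $\|h-\mathrm{id}\|_{C^{13}}\le\eps$. Mark two points $c_1,c_2\in[-1,1]$ with $c_1-c_2\ge\eta$. For a field $v$, let $A$ be the affine function that agrees with $v$ at the marked points, and put
$$h^\#v=A+h^*(v-A).$$

\begin{lem}\label{jump}
Let $\eps$ be small. For every $(\kappa,1)$-tame pair $(q,\sigma)$ with $\kappa\le1$ there is a $(\kappa+C\eps,1)$-tame pair $(\tilde q,\tilde\sigma)$ such that
$$\langle\tilde q,v\rangle=\langle q,h^\#v\rangle,\qquad\int\tilde\sigma\le\int\sigma+C\eps\,m_1(\sigma).$$
Moreover, $m_1(\tilde\sigma)\ge m_1(\sigma)/2$, and $\tilde\sigma\ge\sigma$ outside $\D_4$.
\end{lem}

\begin{proof}
Assume $m_1(\sigma)=1$. Applying \eqref{ext} to $h^{-1}-\mathrm{id}$, we extend $h^{-1}$ to a diffeomorphism $H$ of $\HH$ which is the identity outside $\D_3$. Put $\hat q=q\circ H\cdot(\partial H)^2$. In $\D_3$ we have $q=O(y^{-9})$ and $q'=O(y^{-10})$, so $|\db\hat q|\le C\eps$.

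The field $h^*(v-A)$ extends as $((V-A)\,\partial H)\circ H^{-1}$. Change variables by $H$. The term containing $\db H\,d\bar z$ is the differential of a compactly supported form of size $O(y)$, so it integrates to zero. We obtain
$$\langle q,h^\#v\rangle=\Re\int_\HH\big(\hat q\,\db V+(V-A)\,\db\hat q\big).$$
Insert the Cauchy formula
$$(V-A)(\zeta)=-\frac1\pi\int_\C\frac{(\zeta-c_1)(\zeta-c_2)}{(z-\zeta)(z-c_1)(z-c_2)}\,\db V(z)\,dx\,dy.$$
This gives $\langle q,h^\#v\rangle=\Re\int_\HH\tilde q\,\db V$, where $\tilde q$ is independent of $V$ and
$$|\tilde q-\hat q|\le\sigma_1:=\frac{C\eps}{|z-c_1|\,|z-c_2|\,|z+i|}.$$
The integral vanishes whenever $V=0$ near $\R$. So $\tilde q$ is holomorphic, by Weyl's Lemma.

Put $\tilde\sigma=\sigma\circ H\cdot|\partial H|^2+\sigma_1$. The mass estimate follows from $|\partial H|^2=\operatorname{Jac}H+|\db H|^2$. The density $\sigma_1$ is tame. The function $\nu=y|\partial H|/\Im H$ is even in $y$ and equals $1$ on $\R$, so $|\nu-1|+y|\nabla\nu|\le C\eps y^2$. Finally, $H$ changes $y^2/(|z|^2+1)$ by a factor $1+O(\eps)$. Tameness follows as in Lemma \ref{pick}. The last two claims hold because $H(i)=i$ and $H=\mathrm{id}$ outside $\D_3$.
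\end{proof}

\section{From the Schwarz Lemma to exponential dichotomy}\label{lin}

For distinct points $x_1,x_2,x_3\in\R$, put
$$D=\log\frac{|x_2-x_1|}{|x_3-x_1|},\qquad
\dot D=\frac{v(x_2)-v(x_1)}{x_2-x_1}-\frac{v(x_3)-v(x_1)}{x_3-x_1}.$$
Thus $\dot D$ is the derivative of $D$ when the points move with velocity $v$. For a function $v$ on a set $P$, let $[v]_P$ be the supremum of $|\dot D|/(1+|D|)$ over all triples in $P$.

Given a chain $(f_j)$ and vectors $X_j\in\BB$, we write $E_j=X_j-D\RR(f_{j-1})X_{j-1}$. Let $(p,r)$ be the return of $f_j$. Under the perturbation $X_j$, let $\dot r$ be the derivative of $r$, and let $w_j$ be the velocity of the points of $O_j=\{f_j^k(0):0\le k<p\}$.

\begin{thm}\label{dich}
There are $\eps,\rho>0$, $\lambda<1$ and $C$ such that for any two-sided chain of $(\eps,\rho)$-links and any bounded sequence $(X_j)$,
$$\|X_j\|+[w_j]_{O_j}+\frac{|\dot r/r|}{\log(1/|r|)}\le C\sup_i\lambda^{|i-j|}\|E_i\|.$$
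\end{thm}

Until \S\ref{end} we consider a finite chain $f_0\to\dots\to f_N$ and assume that $X_0=X_N=0$. The smallness of $\eps$ may depend on $N$, but \emph{the constants $C$ do not}.

\subsection{Gluing a chain}
Choose $f_*=\phi_*\circ Q\in\KK$ within $\eps$ of $f_0$. Define diffeomorphisms $h_j$ near $\core f_j$ by
$$f_0=h_0\circ f_*,\qquad f_j=h_j\circ\RR f_{j-1}.$$
Let $U_j$ be the $\eta'$-neighborhood of $\core f_j$. We take $\eta'$ in Lemma \ref{gap} so small that $h_j$ is defined near $\overline{U_j}$ and $\overline{U_j}\subset(-a,a)$. Multiply $h_j-\mathrm{id}$ by a cutoff function supported in $U_j$ and equal to $1$ on the $\eta'/2$-neighborhood of the core. Then $\|h_j-\mathrm{id}\|_{C^{13}}\le C\eps$. The marked points for $h_j$ are the endpoints of $\core f_j$.

Let $p_j$ and $r_j$ be the products of the first $j$ periods and of the first $j$ scaling factors. Put
$$\hat h_j=(h_j)_{[r_j]},\qquad F_j=\hat h_j\circ\dots\circ\hat h_0\circ f_*,\qquad F=F_N,\qquad I^j=r_j\core f_j.$$
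By Lemma \ref{gap} and induction, $F_j^{p_j}=(f_j)_{[r_j]}$ on $I^j$, and the intermediate images of $I^j$ miss $r_jU_j$ and $(-|r_j|,|r_j|)$. So the \emph{pieces} $I^j_n=F_j^n(I^j)$, $1\le n\le p_j$, are pairwise disjoint. The maps $\hat h_i$ with $i>j$ are supported in $r_j[-2\rho,2\rho]$. Hence the rescaled marked points of level $j$ are $F^{p_j}(0)$ and $F^{2p_j}(0)$. Let $P=\{F^n(0):n\ge0\}$.

Now replace each $\phi_j$ by $\phi_j+tX_j$, keeping the cutoff functions. We get a family $F_t$. Let $v$ be the velocity of the points of $P$ at $t=0$. Since $X_N=0$, we have $v(x)=(\dot r_N/r_N)x$ on $P\cap I^N$. Pulling back to the other pieces, we see that $v$ is well defined and extends to a smooth field supported in $(-a,a)$. We will not need any bound on this extension.

Let $v_j$ be the velocity in the moving coordinate $x/r_j$. Up to rescaling, it differs from $v$ by a linear function. With $c_1,c_2$ the marked points of $f_j$, we have
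\begin{equation}\label{marked}
v_j(0)=0,\qquad v_j(c_1)=X_j(0),\qquad v_j(c_2)=f_j'(c_1)X_j(0)+X_j(Q(c_1)).
\end{equation}
Let $A_j$ be the affine function that agrees with $v_j$ at $c_1,c_2$, and put
$$\tau_j=h_j^*A_j-A_j-\dot h_j/h_j'.$$
Then $\tau_0=0$. Before the cutoff, $\dot h_j\circ\phi_g=X_j-(h_j'\circ\phi_g)(X_j-E_j)$, where $g=\RR f_{j-1}$. Together with \eqref{marked}, this gives
\begin{equation}\label{tau}
\|\tau_j\|_{C^{12}}\le C(\|E_j\|+\eps\|X_j\|).
\end{equation}
Define fields $v^N=v$ and
\begin{equation}\label{stage}
v^{j-1}=\hat h_j^\#v^j+(\tau_j)_{[r_j]},\qquad0\le j\le N.
\end{equation}
By the chain rule, $v^j$ is the velocity of the points of $(\hat h_N\circ\dots\circ\hat h_{j+1})^{-1}(P)$. Since $f_*$ does not move,
\begin{equation}\label{loop}
v^{-1}(f_*(0))=0,\qquad v=Q^*\phi_*^*v^{-1}\quad\text{on }P.
\end{equation}

\subsection{Summability of masses}
Fix a triple in $P$, and put
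$$q_0=\frac{x_3-x_2}{(z-x_1)(z-x_2)(z-x_3)},\qquad\sigma_0=|q_0|.$$
This pair is tame, $\int\sigma_0\le C(1+|D|)$, and $\langle q_0,v\rangle=\frac\pi2\dot D$.

We pass from $(q_n,\sigma_n)$ to $(q_{n+1},\sigma_{n+1})$ in three steps. First apply Lemma \ref{fold}. Then pull back by the univalent map $\psi=\phi_*^{-1}$, using Lemma \ref{pick}. Finally apply the rescaled Lemma \ref{jump} to $\hat h_0,\dots,\hat h_N$, in this order. If $N\eps$ is small, all the pairs involved are almost tame.

Let $m_{j,n}$ and $\Delta_{j,n}$ be the mass and the defect of $(q_n,\sigma_n)$ at scale $r_j$. Just before $\hat h_j$ is applied, the mass at scale $r_j$ is at most $2m_{j,n+1}$. Therefore
\begin{equation}\label{balance}
\int\sigma_{n+1}\le\int\sigma_n-\frac18\sum_j\Delta_{j,n}+C\eps\sum_jm_{j,n+1}.
\end{equation}

Let $u$ be a field supported in $(-a,a)$ such that $\hat h_0^\#\cdots\hat h_N^\#u$ vanishes at $f_*(0)$. Put $Tu=Q^*\phi_*^*\hat h_0^\#\cdots\hat h_N^\#u$. The inequality $\psi(-x)\le x^\ell$ shows that $Tu$ is again supported in $(-a,a)$. Using extensions supported in $\C_a$ at the second step, we get
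\begin{equation}\label{dual}
\langle q_{n+1},u\rangle=\langle q_n,Tu\rangle.
\end{equation}
If $u$ vanishes on $P$, then $Tu$ is defined and vanishes on $P$. By induction, \emph{$\langle q_n,u\rangle$ depends only on $u|P$} for fields supported in $(-a,a)$.

\begin{lem}\label{summable}
We have $\sum_{n\ge0}\sum_{j=0}^Nm_{j,n}\le C(1+|D|)$.
\end{lem}

\begin{proof}
Fix a smooth field $\xi$, supported in $(-2\eta,2\eta)$, with $\xi(x)=x$ on $[-\eta,\eta]$. For $0\le n<p_j$, let $\xi^{j,n}$ be the pullback of $\xi_{[r_j]}$ under the diffeomorphism $F_j^n:I^j_{p_j-n}\to I^j$. Let $\xi^{j,p_j}=(f_j^*\xi)_{[r_j]}$.

We claim that $T\xi^{j,n}=\xi^{j,n+1}$ on $P$ for $0\le n<p_j$. If $i>j$, the field $\xi^{j,n}$ is linear on $r_iU_i$, so $\hat h_i^\#$ does not change it. Since $\xi$ vanishes at the endpoints of $\core f_j$, the field $\xi^{j,n}$ vanishes at $F^k(0)$ for $1\le k\le p_j$ and for $k=2p_j$. These points include $F(0)$ and the marked points of all levels $i\le j$. So for these $i$ the operator $\hat h_i^\#$ acts as $\hat h_i^*$. Thus $T\xi^{j,n}$ is defined and equals $F_j^*\xi^{j,n}$ on $P$, which proves the claim.

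The field $f_j^*\xi$ vanishes near $0$ and has bounded $C^{12}$-norm. So \eqref{dual} and Lemma \ref{flat} give
\begin{align}
m_{j,n}&\le\tfrac12m_{j,n-p_j}+C\Delta_{j,n-p_j}+C\Delta_{j,n}&&(n\ge p_j),\label{late}\\
m_{j,n}&\le|\langle q_0,\xi^{j,n}\rangle|+C\Delta_{j,n}&&(n<p_j).\label{early}
\end{align}

Let us sum the first terms in \eqref{early}. Each piece of level $j$ is parametrized by $\core f_j$ through the inverse branch used above. For nested pieces of levels $j$ and $j+1$, the parametrizations differ by a map $H:\core f_{j+1}\to\core f_j$. This map is either the scaling by $r$, or the composition of $h_{j+1}^{-1}$, this scaling, and an inverse branch $\Gamma_k\circ\Gamma_p^{-1}$ of the return of $f_j$. By Lemma \ref{sums} and Proposition \ref{bounds}, $|H'|\le C\rho$, and $H''/H'$, $H'''/H'$ are bounded.

Consequently, the lengths of nested pieces shrink at least by half from one level to the next. Also, if $\xi^{j,n}$ lives on a piece of length $d$, its derivatives of orders $0,1,2$ are bounded by $Cd$, $C$, $C/d$. Let $\delta_1\le\delta_2$ be the numbers $|x_2-x_1|$, $|x_3-x_1|$. Then
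$$|\langle q_0,\xi^{j,n}\rangle|\le C\min(1,\ d/\delta_1,\ \delta_2/d).$$
Only the three nests of pieces around $x_1,x_2,x_3$ contribute. The sum over all $j$ and all $n<p_j$ is therefore at most $C(1+\log(\delta_2/\delta_1))=C(1+|D|)$.

Let $\mathbf m$ and $\mathbf d$ be the sums of $m_{j,n}$ and $\Delta_{j,n}$ over all $j$ and all $n\le n_0$. By \eqref{late} and \eqref{early}, $\mathbf m\le C(1+|D|)+C\mathbf d$. By \eqref{balance} and $\sum_j\Delta_{j,n_0}\le\int\sigma_{n_0}$, we have $\mathbf d\le C(1+|D|)+C\eps\,\mathbf m$. For small $\eps$ this bounds $\mathbf m$ independently of $n_0$.
\end{proof}

Following \eqref{loop} and \eqref{stage} through the three steps, and using \eqref{smooth}, we obtain
$$|\langle q_n,v\rangle-\langle q_{n+1},v\rangle|\le C\sum_jm_{j,n+1}\|\tau_j\|_{C^{12}}.$$
Since $v$ is smooth and $m_{0,n}\to0$, we also have $\langle q_n,v\rangle\to0$. Summing over $n$, and using Lemma \ref{summable} and \eqref{tau}, we conclude that
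\begin{equation}\label{B}
B:=[v]_P\le C\max_j\big(\|E_j\|+\eps\|X_j\|\big).
\end{equation}

\subsection{From the critical orbit to the maps}

\begin{lem}\label{recover}
For $0<j<N$ we have $\|X_j\|\le C(B+\rho\|X_{j-1}\|+\|E_j\|)$.
\end{lem}

\begin{proof}
Write $f=\phi\circ Q=f_{j-1}$, $X=X_{j-1}$, $g=\RR f$, and use the notation of \S\ref{real} for this return. The points $c_1,c_2$ refer to $f_j$. Put $u=v_j(c_1)/c_1$.

The set $P/r_j$ contains $0$, $c_1$, and a point $x_*\in\core f_j$ with $|f_j(x_*)|\le2\rho$. Their $f_j$-images are definitely separated, and hence so are their $Q$-images $Y_1,Y_2,Y_3$. The velocity of $Y_i$ is $\ell uY_i+O(B)$. Let $V_0$ be the quadratic polynomial that interpolates these velocities. Then $V_0=\ell uY+O(B)$ on $\Omega$.

Define $V_k$ on $\Gamma_k(\Omega)$ by $V_k\circ\Gamma_k=\dot\Gamma_k+\Gamma_k'V_0$. Then $V_{k+1}\circ f=f'V_k+\dot f$. For $k<p$, the field $V_k$ agrees with $v_{j-1}$ at the three points $\Gamma_k(Y_i)$. Put
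$$\beta_k=\sup_\Omega|V_k'''\circ\Gamma_k\cdot\Gamma_k'^2|.$$
By interpolation, $V_k'$ differs by $O(\beta_k+B)$ from the slope of $v_{j-1}$ between two of these points. Compare this slope with the slopes to $0$ and to $f(0)$, using the definition of $B$ and \eqref{marked}. On $\Gamma_k(\Omega)$ we get
\begin{equation}\label{Vk}
\begin{aligned}
|V_k'-V_k/x|&\le C\big(\beta_k+B\log(3/s_k)\big),\\
|V_k|+|V_k'|&\le C\big(\beta_k+\|X\|+B\log(3/d_k)\big).
\end{aligned}
\end{equation}

Differentiating the chain rule for the Schwarzian gives
$$V_{k+1}'''\circ f\cdot f'^2=V_k'''+2V_k'\,Sf+V_k\,(Sf)'+\partial_t(Sf).$$
Here $Sf=-(\ell^2-1)/2x^2+(S\phi\circ Q)Q'^2$. The first summand contributes $-(\ell^2-1)(V_k'-V_k/x)/x^2$. The second is bounded with its derivative, and its variation is $O(\|X\|)$. Hence
$$\beta_{k+1}\le\beta_k+Cs_k^2\big(\beta_k+B\log(3/s_k)\big)+Cd_k^2\big(\beta_k+\|X\|+B\log(3/d_k)\big).$$
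The same computation for $\phi$ on $|r|^\ell\Omega$ gives $\beta_1\le Cd_1^2(\beta_1+\|X\|+B\log(3/d_1))$. By Lemma \ref{sums}, $\beta_k\le C(B+\rho\|X\|)$ for all $k$.

At the last step, with $V=V_{p-1}$, we have
$$V_p'\circ f=V'+(\ell-1)\frac Vx+VQ'\,\frac{\phi''}{\phi'}\circ Q+\frac{X'}{\phi'}\circ Q.$$
By \eqref{Vk}, the oscillation of the right-hand side is $O(B+\rho\|X\|)$. So $V_p$ is affine up to an error $O(|r|(B+\rho\|X\|))$. Recall that $\Gamma_p=r\phi_g$. It follows that
$$X_j=A\circ\phi_g-\ell uY\phi_g'+O(\delta)\quad\text{on }\Omega,$$
where $A$ is affine and $\delta=B+\rho\|X\|+\|E_j\|+\eps\|X_j\|$.

Evaluate this at $Y=0$ and $Y=Q(c_1)$, and compare with \eqref{marked}. Since $v_j(c_2)=uc_2+O(B)$, $|u|\le C\|X_j\|$ and $\|g-f_j\|<\eps$, we find that $A(x)=ux+O(\delta)$. Now evaluate at $Y=1$ to get $0=u\,(g'(-1)-1)+O(\delta)$. The multiplier $g'(-1)$ is definitely greater than $1$. So $u=O(\delta)$ and $\|X_j\|\le C\delta$. For small $\eps$ this is the claim.
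\end{proof}

\subsection{Proof of Theorem \ref{dich}}\label{end}
For small $\rho$ and $\eps$, \eqref{B} and Lemma \ref{recover} give
\begin{equation}\label{finite}
B+\max\|X_j\|\le C\max\|E_j\|.
\end{equation}
Clearly $[w_j]_{O_j}\le B$. Applying the definition of $B$ to the triple $0$, $F^{p_j}(0)$, $F^{p_{j+1}}(0)$, and using \eqref{marked}, we also get $|\dot r/r|\le C\log(1/|r|)\max\|E_i\|$.

Now take a two-sided chain and fix $j$. Apply these estimates on $[j-N,j+N]$ to the vectors $\chi_iX_i$, where $\chi_i=1-|i-j|/N$. Their errors are $\chi_{i-1}E_i+(\chi_i-\chi_{i-1})X_i$. Since $C$ is independent of $N$, we can choose $N$, and then $\eps$, so that the left-hand side in Theorem \ref{dich} is at most
\begin{equation}\label{local}
C\max_{|i-j|\le N}\|E_i\|+\frac14\max_{|i-j|\le N}\|X_i\|.
\end{equation}
Iterating this bound proves the theorem with $\lambda=2^{-1/N}$.\qed

\section{Horseshoe}\label{horse}

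\subsection{Closing}
Fix $\eps,\rho$ as in Theorem \ref{dich}, and let $\eps_1>0$ be much smaller than $\eps$ and $\eta$. Call a link \emph{good} if it is an $(\eps_1,\rho^2)$-link that satisfies \eqref{alt} with $3\eta$ in place of $2\eta$.

\begin{lem}\label{closing}
Let $(f_j)$ be a periodic chain of good links with jumps $e_j$. It can be deformed, through periodic chains with jumps $(1-t)e_j$, $0\le t\le1$, to a periodic orbit of renormalization. The order of the intervals of each return does not change. The velocity $(X_j)$ of the deformation satisfies
$$\|X_j\|+[w_j]_{O_j}\le C\sup_i\lambda^{|i-j|}\|e_i\|.$$
\end{lem}

\begin{proof}
The derivative of the map $(f_j)\mapsto(f_j-\RR f_{j-1})$ is the identity minus a compact operator. By Theorem \ref{dich} it is injective, and hence invertible. So the deformation exists locally and has the stated speed.

Along it, the maps $f_j$ and the numbers $\log\log(1/|r|)$ move by $O(\eps_1)$. So the inequalities defining an $(\eps,\rho)$-link hold with a margin, and the chain has a limit at the end of any interval of existence. The returns pass to the limit. The exact period of $b$ is preserved, since $b$ stays uniformly repelling. A map with a return has $f(0)<1$, so we do not leave $\UU_\ell$. By Lemma \ref{gap}, the deformation continues up to $t=1$. At that moment $\RR f_j=f_{j+1}$ maps $[-1,1]$ into itself, so each return is an iterate of $R$.
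\end{proof}

Given a sequence of combinatorics, call a level $n$ \emph{regular} unless $\theta_{n-1}$ is the doubling and $\theta_n$ is not. Of any two consecutive levels, at least one is regular.

By Proposition \ref{bounds}, there is an $L$ such that $L$ renormalizations of an infinitely renormalizable map near $\KK$ have scaling factor less than $\rho^2$. Suppose that the orbit of $f$ stays within $\eps_1/2$ of $\KK$, and that $n'\ge n+L$ is regular. Then $R^{n'-n}$ defines a good link from $R^nf$ to any map of $\UU_\ell$ within $\eps_1/2$ of $R^{n'}f$. Indeed, $b$ has exact period $p$ unless $\theta_{n'-1}$ is the doubling. In that case $\theta_{n'}$ is the doubling too, and $R^{n'}f(0)<1-4\eta$.

\subsection{Periodic points}
We use the following known result for even $\ell$: for each periodic sequence of combinatorics, $R$ has exactly one periodic point with this combinatorics. It is due to Sullivan and McMullen \cite{S,McM}, and is contained in \cite{AL}. See \cite[\S1]{GY} for its formulation for analytic maps $\phi\circ Q$.

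\begin{lem}\label{unique}
The same statement holds in $\UU_\ell$ for every real $\ell\ge\ell_0$.
\end{lem}

\begin{proof}
After a shift, we may assume that level $0$ is regular. Let $\ell$ vary in a compact interval $I\subset[\ell_0,\infty)$ that contains the given exponent and an even integer. Let $n$ be any sufficiently large multiple of the period of the sequence. Consider the set of pairs $(\ell,f)$ such that $R^nf=f$ with the given combinatorics.

By Proposition \ref{bounds}, such $f$ belong to $\KK_\ell$. The period $p$ of the return is fixed, and $1<|Df^p(b)|\le C(p)|r|^{\ell-1}$, so $|r|$ is bounded below. Therefore our set is compact.

Theorem \ref{dich}, applied to a high iterate of $R^n$, shows that $1$ is not an eigenvalue of the compact operator $DR^n(f)$. By the Implicit Function Theorem, our set is a finite covering of $I$. It has one point over the even integer, and hence one point over each $\ell\in I$.
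\end{proof}

\subsection{Exponential convergence}

\begin{thm}\label{conv}
There is a $\lambda<1$ such that every bounded family has constants $C$, $n_0$ with the following property. Let $f,\tilde f$ be infinitely renormalizable maps in the family whose first $N$ combinatorics agree. Then for $0\le n\le N$,
$$\sup_{[-1,1]}|R^nf-R^n\tilde f|\le C(\lambda^n+\lambda^{N-n}).$$
Moreover, let $n_0\le n\le N-n_0$, and let $p$ be the renormalization period of $R^nf$. For corresponding triples among the first $p$ points of the critical orbits of $R^nf$ and $R^n\tilde f$,
$$|D-\tilde D|\le C(\lambda^n+\lambda^{N-n})(1+|D|).$$
\end{thm}

\begin{proof}
Fix $\delta$ much smaller than $\eps_1$. After discarding a bounded number of levels, we may assume that both orbits stay within $\delta$ of $\KK$.

\emph{Step 1: close encounters.} Since $\KK$ is compact, there is an $L_0$ with the following property. Among any $L_0$ regular levels below $N$, spaced at least $L$ apart, there are two, $k<k'$, such that
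$$\|R^kf-R^{k'}f\|<3\delta,\qquad\|R^k\tilde f-R^{k'}\tilde f\|<3\delta,$$
and such that either both or neither of $\theta_k,\theta_{k'}$ are the doubling. Close up both segments by Lemma \ref{closing}. By Lemma \ref{unique} we get the same periodic point, with the repeated word $\theta_k\dots\theta_{k'-1}$. It is $C\delta$-close to $R^kf$ and to $R^k\tilde f$. The levels between consecutive copies of the word are regular.

We obtain such a level $n_1\le C$, with periodic point $g$ and word $\mathbf w$. We obtain another one $n_2\ge N-C$, with periodic point $g'$ and word $\mathbf w'$.

\emph{Step 2: the way back.} Let $G$ be the periodic point with the word $(\mathbf w')^{L_0+2}\mathbf w^{L_0+2}$. Apply Step 1 to $G$, using the levels between consecutive copies of $\mathbf w'$. By Lemma \ref{unique}, some $R^iG$ is $C\delta$-close to $g'$. In the same way, $R^{i'}G$ is $C\delta$-close to $g$ for some regular level $i'\ge i+L$.

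\emph{Step 3: a common shadow.} We may assume that $n_1+3L\le n\le n_2-3L$. Cut $[n_1,n_2]$ at regular levels into blocks of length between $L$ and $3L$. Make one of the cuts at $n$ if $n$ is regular, and at $n-1$ otherwise.

Follow the orbit of $f$ from $n_1$ to $n_2$, jump to $R^iG$, follow the orbit of $G$ to $i'$, and jump back to $R^{n_1}f$. This is a periodic chain of good links with two jumps per period. Do the same for $\tilde f$. By Lemmas \ref{closing} and \ref{unique}, both chains deform to the \emph{same} periodic orbit.

In the block containing $[n,n+1]$, the speed of both deformations is $O(\lambda^n+\lambda^{N-n})$, with a new $\lambda$. Integrating the bound on $[w_j]_{O_j}$ gives the estimate for $D$. Integrating the bound on $\|X_j\|$ gives the first estimate at regular levels, even in the norm $\|\cdot\|$. A non-regular level is obtained from a regular one by a doubling renormalization, which is uniformly Lipschitz near $\KK$.
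\end{proof}

\subsection{Construction of the horseshoe}
For $\theta\in\Theta^\Z$, take the periodic point with the word $\theta_{-n}\dots\theta_n$ and renormalize it $n$ times. By Theorem \ref{conv}, these maps converge as $n\to\infty$ to some $\pi(\theta)\in\KK$, and $\pi$ is continuous. As in Lemma \ref{unique}, renormalization with fixed combinatorics passes to the limit. So $\pi$ semi-conjugates the shift to $R$.

Theorem \ref{conv}, started far in the past, shows that no other bounded two-sided orbit has combinatorics $\theta$. With $N\to\infty$, it gives exponential attraction. This proves parts (1) and (2) of the Main Theorem.

\subsection{Hyperbolicity}
Cut an orbit of the horseshoe at regular levels into blocks of length between $L$ and $3L$. We get a chain $(f_j)$ without jumps. The next statement is part (3) of the Main Theorem.

\begin{thm}\label{hyp}
There are rank one projections $\Pi_j$ of $\BB$ such that $D\RR\,\Pi_j=\Pi_{j+1}D\RR$, the operator $D\RR$ is an isomorphism between their images, and
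$$\|D\RR^n(1-\Pi_j)\|\le C\lambda^n,\qquad\|D\RR^{-n}\Pi_j\|\le C\lambda^n,\qquad n\ge0.$$
The constants $C$ and $\lambda<1$ depend only on $\ell$.
\end{thm}

\begin{proof}
Assume first that the chain is periodic, with $R^kf_0=f_0$. By Theorem \ref{dich}, the compact operator $DR^k(f_0)$ has no spectrum on the unit circle. Let $\Pi_j$ be the unstable spectral projections. For $X\in\BB$, put $X_i=D\RR^{i-j}(1-\Pi_j)X$ for $i\ge j$, and $X_i=-D\RR^{i-j}\Pi_jX$ for $i<j$. This sequence is bounded, $E_j=X$, and the other $E_i$ vanish. So Theorem \ref{dich} gives the two estimates.

Let us find the rank. By the proof of Theorem \ref{conv}, the local stable manifold of $f_0$ consists exactly of the nearby maps with the same kneading sequence. Its complement is the disjoint union of two open sets, where the kneading sequence is larger and where it is smaller. Both sets accumulate on $f_0$. To see this, take boundary points of the corresponding two sets in the family $|x|^\ell+c$, and apply high iterates of $R^k$ near them. So the stable manifold separates every small neighborhood of $f_0$, and its codimension is one.

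A general chain is a limit of periodic ones that have the same blocks on longer and longer intervals. On each fixed block, the operators $D\RR$ converge in norm. Apply \eqref{local} repeatedly to the differences of the corresponding sequences $(X_i)$. It shows that each $X_i$ converges, uniformly over $\|X\|\le1$. Hence the projections converge in norm, and their limits have the required properties.
\end{proof}

\end{document}
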